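\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\bC}{\mathbf C}
\newcommand{\bg}{\mathbf g}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ta}{\Theta}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

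\title{Hyperbolic sine-Gordon model on the plane for $\beta^2<4\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct invariant Gibbs dynamics for the hyperbolic sine-Gordon model in two space dimensions, for every $0<\beta^2<4\pi$ and every coupling constant. This is the whole range in which the imaginary multiplicative chaos exists at a fixed time. (i)~On the plane, the regularized solutions converge globally in time for every initial law that is locally absolutely continuous with respect to the free field, and the infinite volume Gibbs measures are invariant. (ii)~The same holds on the torus, where the dynamics was known only for $\beta^2$ up to about $2.046\pi$. We treat both the damped equation forced by space-time white noise and the deterministic equation. The main ingredient is an estimate on null planes for the nonlinearity of the true solution, which we obtain from invariance of the Gibbs measure and time reversal. It controls the linearized flow, and no fixed point argument for the limiting equation is needed.
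\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hyperbolic sine-Gordon model}

We consider the equation
\begin{equation}\label{SG}
\LL u+\lambda\sin(\beta u)=\sqrt{2\nu}\,\xi,\qquad \LL=\dt^2+\nu\dt+1-\Delta,
\end{equation}
for a real field $u$ on $\R_+\times\R^2$. Here $\beta>0$, $\lambda\in\R$, $0\le\nu\le1$, and $\xi$ is a space-time white noise. For $\nu=1$ this is the hyperbolic sine-Gordon model, the canonical stochastic quantization of the Euclidean sine-Gordon field. For $\nu=0$ it is a Hamiltonian equation. In both cases, with $\vec u=(u,\dt u)$, one expects invariance of the formal Gibbs measure
\[
Z^{-1}\exp\Big(\frac\lambda\beta\int\cos(\beta u)\,dx\Big)\,d\vec\mu(\vec u),\qquad \vec\mu=\mu\otimes\mu_0 .
\]
Here $\mu$ is the Gaussian free field, whose covariance is the Green function $G$ of $1-\Delta$, and $\mu_0$ is the spatial white noise measure.

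Oh, Tolomeo, Wang, and Zheng \cite{OTWZ} constructed invariant Gibbs dynamics on the plane for polynomial nonlinearities; see also \cite{Tol,BL}. Their proof rests on a deterministic local theory, which polynomial models have because Wick powers are only logarithmically singular. The sine-Gordon nonlinearity has a power singularity of order
\[
\alpha=\frac{\beta^2}{4\pi},
\]
and for most $\alpha<1$ no local theory is known, even on the torus. Our aim is to construct the dynamics for all $\alpha<1$, on the plane and on the torus.

\subsection{Review of the periodic problem}

Since $\mu$ lives on distributions, \eqref{SG} has to be renormalized. Let $B_R$ be the ball of radius $R$ about the origin. Fix an even function $\chi_1\in C_c^\infty(B_1)$ with $\chi_1\ge0$ and $\int\chi_1=1$, and put $\chi_N=N^2\chi_1(N\cdot)$. For a mollifier $\chi$, set
\[
\Ta_\chi(u)=\gamma_\chi e^{i\beta\chi*u},\qquad \gamma_\chi=\exp\Big(\frac{\beta^2}2\jb{\chi,G*\chi}\Big).
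\]
For $\alpha<1$, the fields $\Ta_{\chi_N}(u)$ converge under $\mu$ to the imaginary multiplicative chaos $\Ta(u)$, which has regularity just below $-\alpha$. For $\alpha\ge1$ their variance blows up. The regularized equation is
\begin{equation}\label{SGN}
\LL u+\lambda\,\chi*\big(g\Im\Ta_\chi(u)\big)=\sqrt{2\nu}\,\xi ,
\end{equation}
where either $g\equiv1$ or $g$ is a \emph{cutoff}, that is, $g\in C_c^\infty(\R^2;[0,1])$. For a cutoff $g$, the associated Gibbs measure is $\vec\rho_{g,\chi}=\rho_{g,\chi}\otimes\mu_0$, where
\[
d\rho_{g,\chi}=Z_{g,\chi}^{-1}e^{-U_g}d\mu,\qquad U_g(u)=-\frac\lambda\beta\int g\Re\Ta_\chi(u)\,dx .
\]
For $\alpha<1$, $\rho_{g,\chi_N}$ converges in total variation to a measure $\rho_g$. The same is true on a torus with $g\equiv1$; see \cite{Fro,ORSW2}.

The equation was introduced in \cite{ORSW1}. Oh, Robert, Sosoe, and Wang \cite{ORSW2} constructed the invariant dynamics on the torus for $\nu=1$ and $\beta^2<2\pi$. They write $u=\Psi+v$, where $\Psi$ is the linear solution, and solve for $v$. The Duhamel operator gains one derivative, so the product $\Ta(\Psi)e^{i\beta v}$ makes sense when $1-\alpha>\alpha$, which explains the threshold $2\pi$. Zine \cite{Zine} crossed this threshold by proving dispersive smoothing for $\Ta(\Psi)$ and weighted estimates for cone multipliers. He reached $\beta^2\approx2.046\pi$ and identified $6\pi$ as a critical value for the hyperbolic model. To our knowledge this is the best result so far. For instance, the recent relaxation estimates of Barashkov, Di Ges\`u, and Laarne \cite{BDL} hold on the lattice for all $\beta^2<4\pi$, but the continuum dynamics was not available in most of that range. For the parabolic model, by contrast, the local theory extends to $8\pi$ \cite{HS,CHS} and the global theory to $6\pi$ \cite{BC}.

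\subsection{Main result}

Write $\vec H^s=H^s\times H^{s-1}$ and
\[
\bC_R=\{(t,x):t\ge0,\ |x|+t\le R\}.
\]
We call a law of initial data \emph{admissible} if its restriction to each ball is absolutely continuous with respect to that of $\vec\mu$. An example is $\vec\mu$ shifted by any element of $\vec H^1_\loc(\R^2)$. Initial data are always independent of the noise.

\begin{theorem}\label{THM:1}
Let $0<\beta^2<4\pi$, $\lambda\in\R$, and $0\le\nu\le1$.

\smallskip\noindent
\textup{(i)} Let $g_n$ be cutoffs with $g_n=1$ on $B_n$. The measures $\rho_{g_n}$ are tight on $H^{-3}_\loc(\R^2)$. For every limit point $\rho_\infty$, the Gibbs measure $\vec\rho_\infty=\rho_\infty\otimes\mu_0$ is admissible.

\smallskip\noindent
\textup{(ii)} Let the initial data have an admissible law, and let $u_N$ solve \eqref{SGN} on $\R^2$ with $g\equiv1$ and $\chi=\chi_N$. For every $\eps>0$, $\vec u_N$ converges in probability in $C(\R_+;\vec H^{-\eps}_\loc(\R^2))$ to a process $\vec u$, which does not depend on the choice of $\chi_1$. The law of $\vec u(t)$ is admissible for every $t$, and
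\begin{equation}\label{SGR}
\LL u+\lambda\Im\Ta(u)=\sqrt{2\nu}\,\xi
\end{equation}
in the sense of distributions. For $R'>R$, the restriction of $u$ to $\bC_R$ is a measurable function of the data and the noise in $B_{R'}$. For each $t_0>0$, $\vec u(t_0+\cdot)$ is almost surely the solution with data $\vec u(t_0)$ and the shifted noise.

\smallskip\noindent
\textup{(iii)} If $\vec u(0)$ has law $\vec\rho_\infty$, then so does $\vec u(t)$ for every $t\ge0$.
\end{theorem}

Let $\T^2_\ell=(\R/\ell\mathbb Z)^2$. Denote by $\vec\rho^{\,\ell}$ the Gibbs measure on $\T^2_\ell$, defined as above with $g\equiv1$ and the periodic free field.

\begin{theorem}\label{THM:2}
Let $\beta,\lambda,\nu$ be as above and let $\ell>0$. The solutions of \eqref{SGN} on $\T^2_\ell$, with $g\equiv1$, $\chi=\chi_N$, and initial law $\vec\rho^{\,\ell}$, converge in probability in $C(\R_+;\vec H^{-\eps}(\T^2_\ell))$ for every $\eps>0$. The limit solves \eqref{SGR}, does not depend on $\chi_1$, and has law $\vec\rho^{\,\ell}$ at every time.
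\end{theorem}

The earlier works estimate the Gaussian object $\Ta(\Psi)$ and then treat $v$ deterministically. We estimate $\Ta_\chi(u)$ for the true solution $u$. As in Bourgain's argument \cite{Bou}, invariance gives bounds at fixed times, but these are too weak for $\alpha\ge\frac12$. What we need is cancellation along light rays. The proof has four steps.

\smallskip\noindent
$\bullet$ \textbf{Step 1:} Estimates on null planes.

We show that the trace of $\Ta_\chi(u)$ on any null plane is better than a white noise: its integral against $f$ is controlled by $\|f\|_{L^q}$ for some $q<2$ (Proposition~\ref{PROP:null}). Formally, the energy flux through a null plane is the Euclidean action, so the trace of $u$ should again have the Gibbs law. In one dimension this phenomenon appears in the work of McKean \cite{McK}; see also \cite{BJ}. It is not exact for \eqref{SGN}, which is nonlocal. We switch the interaction off across a null layer of thickness $O(1/N)$ and reverse time, using the identity of Jarzynski and Crooks \cite{Jar,Cro}. In the reversed process the interaction acts only in the layer before the plane is reached, and it shifts the Gaussian trace by a function in $H^1$.

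\smallskip\noindent
$\bullet$ \textbf{Step 2:} Linear waves in a rough potential.

Step 1 bounds the averages of $\Ta_\chi(u)$ over thin null plates. We show that such bounds on a potential control the linear wave flow at regularity $\frac12$ (Proposition~\ref{PROP:lin}). We use the classical angular decomposition of the cone (compare \cite{Cor}), and Fourier restriction norms with a large parameter, as in Haberman and Tataru \cite{HT}.

\smallskip\noindent
$\bullet$ \textbf{Step 3:} Convergence with a spatial cutoff.

We differentiate the solution with respect to the mollifier. The derivative solves the linearized equation with a small source, and its growth factor has finite moments. The use of an invariant measure to control a linearized flow goes back to \cite{CDL,AF}.

\smallskip\noindent
$\bullet$ \textbf{Step 4:} Global well-posedness and invariance.

The limiting dynamics has finite speed of propagation, and the measures $\rho_g$ are locally absolutely continuous, uniformly in $g$. This removes the cutoff and also gives the periodic result.

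\begin{remark}
(i) The solution is characterized as the limit of the regularized solutions. We do not prove uniqueness among all distributional solutions of \eqref{SGR}. We use compactly supported mollifiers, whereas \cite{ORSW2} uses smooth Fourier truncations.

(ii) The range $4\pi\le\beta^2<6\pi$ remains open. There the chaos has infinite variance on time slices and on null planes, so Step 1 fails.

(iii) Infinite volume sine-Gordon measures have been constructed before; see, for example, \cite{FP,Bar}. We prove Theorem~\ref{THM:1}\,(i) because we need uniform local absolute continuity. For large $|\lambda|$ we make no claim of uniqueness of $\rho_\infty$.
\end{remark}

\section{Preliminary}

\subsection{Notations}

Fix exponents with
\begin{equation}\label{exp}
\max(\alpha,\tfrac12)<\sigma<\theta<1,\qquad 1<q<2,\qquad \tfrac2q<1+\sigma-\alpha .
\end{equation}
For $N\ge2$, let $\M_N$ be the convex set of even $\chi\in C_c^\infty(B_{1/N})$ such that
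\[
\chi\ge0,\qquad \int\chi=1,\qquad \|\chi\|_{L^\infty}+N^{-1}\|\nabla\chi\|_{L^\infty}\le C_0N^2 .
\]
We take $C_0$ so large that $\chi_{N'}\in\M_N$ for $N\le N'\le2N$. To compare two choices of $\chi_1$, we require this of both. Constants may depend on $\beta$, $\lambda$, $C_0$, the exponents, and the sizes of the space-time regions involved. They never depend on $N$, $\chi$, $\nu$, or the direction $e$ introduced below.

Given $\chi^0,\chi^1\in\M_N$ and $s\in[0,1]$, we write $\chi=(1-s)\chi^0+s\chi^1$ and $\dot\chi=\chi^1-\chi^0$. Then
\begin{equation}\label{moll}
\gamma_\chi\sim N^\alpha,\qquad |\widehat\chi(k)|\les\min\Big(1,\frac N{|k|}\Big),\qquad |\widehat{\dot\chi}(k)|\les\min\Big(\frac{|k|}N,\frac N{|k|}\Big).
\end{equation}
The derivative of $\Ta_\chi(u)$ in $s$, for fixed $u$, is
\begin{equation}\label{dot}
\dot\Ta_\chi(u)=\big(i\beta\,\dot\chi*u+\beta^2\jb{\dot\chi,G*\chi}\big)\Ta_\chi(u).
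\end{equation}
By \eqref{moll}, both $\jb{\dot\chi,G*\chi}$ and the variance of $\dot\chi*u(x)$ under $\mu$ are $O(1)$.

Given $e\in\R^2$ with $|e|\le1$ and a function $F(t,x)$, set
\[
F[a](x)=F(a+e\cdot x,x).
\]
This is the trace of $F$ on a time slice if $e=0$, and on a null plane if $|e|=1$. Convolution with $\chi$ always acts in $x$ at fixed $t$, so that
\begin{equation}\label{trace}
(\chi*F)[a](x)=\int\chi(y)\,F[a+e\cdot y](x-y)\,dy .
\end{equation}

\subsection{Linear estimates}

We write $\LL^{-1}F(t)=\int_{-\infty}^t\D(t-t')F(t')\,dt'$. The propagator $\D(t)$ has the kernel
\begin{equation}\label{kernel}
\D(t,x)=e^{-\nu t/2}\,\frac{\cos\big(\sqrt{1-\nu^2/4}\,\sqrt{t^2-|x|^2}\big)}{2\pi\sqrt{t^2-|x|^2}}\,\ind_{|x|<t}.
\end{equation}
Hence $\D(t,x)\ge-1$ and $\int|\D(t,x)|\,dx\le t$. Moreover, for $|e|=1$ and $\varphi\ge0$,
\begin{equation}\label{marg}
\int_0^T\!\!\int|\D(t,x)|\,\varphi(t-e\cdot x)\,dx\,dt\le T\int_0^\infty\varphi(a)\,da .
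\end{equation}
Indeed, put $a=t-e\cdot x$, $b=t+e\cdot x$, and $y=e^\perp\cdot x$. Then $t^2-|x|^2=ab-y^2$ and $\int(ab-y^2)_+^{-1/2}dy=\pi$.

Let $\Psi$ be the solution of $\LL\Psi=\sqrt{2\nu}\,\xi$ with the given data. Then \eqref{SGN} means that $u=\Psi+v$, where
\[
v=-\lambda\LL^{-1}\big(\ind_{t\ge0}\,\chi*(g\Im\Ta_\chi(\Psi+v))\big).
\]
The nonlinearity is bounded and globally Lipschitz in $v\in L^\infty$. So there is a unique global solution for every $\Psi$. This remains true if $g$ depends on time.

\begin{lemma}\label{LEM:layer}
Let $\nu>0$ and $|e|=1$.

\noindent\textup{(i)} If $h=\sqrt{2\nu}\,\LL^{-1}F$ with $F\in L^2(\R^3)$, then $\sup_a\|h[a]\|_{H^1}\le\|F\|_{L^2}$.

\noindent\textup{(ii)} Let $H$ be bounded and supported in $\{t-e\cdot x\ge a_*,\ |x|\le R\}$, and let $\chi\in\M_N$. Then $r=\LL^{-1}(\chi*H)$ satisfies
\[
\|r[a]\|_{H^1}\les\int_{-\infty}^{a+1/N}\Big(N\|H[a']\|_{H^{-1}}+\|H[a']\|_{L^2}\Big)\,da' .
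\]
\end{lemma}

\begin{proof}
In the variables $(a,x)$, the equation $\LL r=F$ becomes
\[
(\nu+2e\cdot\nabla)\partial_ar[a]+(1-\Delta)r[a]=F[a].
\]
For $F\in L^2(\R^3)$, the operator $\LL^{-1}$ is a bounded Fourier multiplier, and
\[
\widehat{r[a]}(k)=\int E_k(a-a')\widehat{F[a']}(k)\,da',\qquad
E_k(a)=\frac{\ind_{a>0}\,e^{-az_k}}{\nu+2ie\cdot k},\qquad z_k=\frac{\jb k^2}{\nu+2ie\cdot k}.
\]
Since $\Re z_k=\nu\jb k^2|\nu+2ie\cdot k|^{-2}>0$, we have $\int|E_k|^2da=(2\nu\jb k^2)^{-1}$. The Cauchy--Schwarz inequality gives (i).

For (ii), we may truncate $H$ at a large value of $t-e\cdot x$, since this does not change $r[a]$. By \eqref{trace},
\[
\widehat{r[a]}(k)=\int m_k(a-a')\widehat{H[a']}(k)\,da',\qquad m_k(a)=\int\chi(y)e^{-ik\cdot y}E_k(a+e\cdot y)\,dy .
\]
The kernel $m_k$ vanishes for $a\le-1/N$. Also, $\jb k^2E_k$ is the derivative of $\ind_{a>0}(1-e^{-az_k})$, which is bounded by $2$. Integration by parts in the variable $e\cdot y$ gives $|m_k|\les\jb k^{-2}(N+|k|)$, and (ii) follows.
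\end{proof}

\subsection{Product estimates}

\begin{lemma}\label{LEM:prod}
Let $y$ be real with $\nabla y\in L^2(\R^2)$, and let $r\in H^1(\R^2)$. Then
\[
\|re^{iy}\|_{H^\sigma}\les\|r\|_{H^1}(1+\|\nabla y\|_{L^2})^\theta .
\]
Consequently, for $F\in H^{-\sigma}$ supported in $B_R$,
\[
\|Fe^{iy}\|_{H^{-1}}+\Big|\int Fe^{iy}dx\Big|\les\|F\|_{H^{-\sigma}}(1+\|\nabla y\|_{L^2})^\theta .
\]
\end{lemma}

\begin{proof}
Let $\delta_h$ denote the increment by $h$. Interpolation between $L^2$ and $L^\infty$ gives
$\|\delta_he^{iy}\|_{L^{2/\theta}}\le2(|h|\,\|\nabla y\|_{L^2})^\theta$. Therefore
\[
\|\delta_h(re^{iy})\|_{L^2}\le|h|\,\|\nabla r\|_{L^2}+2\|r\|_{L^{2/(1-\theta)}}|h|^\theta\|\nabla y\|_{L^2}^\theta .
\]
We square this and integrate against $|h|^{-2-2\sigma}$ over $|h|\le1$. The first claim follows from $\sigma<\theta$ and Sobolev's inequality. The second follows by duality.
\end{proof}

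The exponent $\theta<1$ comes from the boundedness of $e^{iy}$. It is what closes the estimate in Section~\ref{SEC:3} without any smallness assumption.

\subsection{Tools from stochastic analysis}

The next lemma is an immediate consequence of Borell's isoperimetric inequality \cite{Bor}; compare \cite{FO}.

\begin{lemma}\label{LEM:Bor}
Let $P$ be a centered Gaussian measure on a separable Fr\'echet space, with Cameron--Martin space $\mathcal H$. Let $X$ be a Borel function. Suppose that there is a set $A$ with $P(A)\ge\frac12$ such that
\[
|X(\psi+h)|\le M(1+\|h\|_{\mathcal H})^\kappa\qquad\text{for all }\psi\in A,\ h\in\mathcal H .
\]
Then $P(|X|>M(1+r)^\kappa)\le e^{-r^2/2}$ for all $r\ge 0$. In particular, $\|X\|_{L^m}\les_\kappa Mm^{\kappa/2}$ for $m\ge1$. If $\kappa<2$, then $\E e^{p|X|}\le C(p,M,\kappa)$ for every $p$.
\end{lemma}

\begin{lemma}\label{LEM:Lus}
Let $P$ be a probability measure on a Polish space, and let $f_N\to f$ in $P$-measure, with values in a Polish space. Suppose that $X_N\to X$ in probability and that the laws of $X_N$ are uniformly absolutely continuous with respect to $P$. Then $f_N(X_N)\to f(X)$ in probability.
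\end{lemma}

\begin{proof}
By uniform absolute continuity, the distance between $f_N(X_N)$ and $f(X_N)$ tends to zero in probability. By Lusin's theorem, $f$ is continuous on a compact set that contains $X_N$ and $X$ with probability close to one, uniformly in $N$.
\end{proof}

For $\nu>0$, extend $\xi$ to $\R^3$ and let $\Psi_*=\sqrt{2\nu}\,\LL^{-1}\xi$. This is the stationary linear solution, and $\vec\Psi_*(t)$ has law $\vec\mu$. Its Cameron--Martin space consists of the functions $h$ in Lemma~\ref{LEM:layer}\,(i), with norm $\|F\|_{L^2}$.

\begin{lemma}\label{LEM:chaos}
Let $f$ be bounded and supported in $B_R$. For $|e|\le1$ and $a\in\R$,
\begin{equation}\label{ch1}
\E\|f\,\Ta_\chi(\Psi_*)[a]\|_{H^{-\sigma}}^2+\E\|f\,\dot\Ta_\chi(\Psi_*)[a]\|_{H^{-\sigma}}^2\les\|f\|_{L^q}^2 .
\end{equation}
Moreover,
\begin{equation}\label{ch2}
\E_\mu\|f\,\dot\Ta_\chi\|^2_{H^{-\sigma}}\les N^{-(\sigma-\alpha)}\|f\|_{L^\infty}^2 .
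\end{equation}
\end{lemma}

\begin{proof}
The covariance of $\Psi_*$ is $C(t,\cdot)=(\dt\D+\nu\D)(|t|)G$. Since $\dt(\dt\D+\nu\D)=-(1-\Delta)\D$, we get
\[
C(t,x)=G(x)-\int_0^{|t|}\D(t',x)\,dt'\le G(x)+|t| .
\]
For $\chi,\chi'\in\M_N$,
\begin{equation}\label{cov}
\E\big[\Ta_\chi(\Psi_*)(t,x)\overline{\Ta_{\chi'}(\Psi_*)(0,0)}\big]=\exp\big(\beta^2\chi*\chi'*C(t,\cdot)(x)\big).
\end{equation}
The mollifiers are nonnegative, and $G(x)=-\frac1{2\pi}\log|x|+O(1)$ on bounded sets. So \eqref{cov} is $\les|x|^{-2\alpha}$ for $|t|,|x|\le2R$.

The covariance of $\dot\Ta_\chi$ is obtained by differentiating \eqref{cov} in both mollifiers. This multiplies it by
\begin{equation}\label{fac}
\beta^2\dot\chi*\dot\chi*C+\beta^4(\dot\chi*\chi*C)^2 .
\end{equation}
By \eqref{moll} and $|\widehat C(t,k)|\les\jb k^{-2}$, this factor is bounded.

The kernel of $\jb\nabla^{-2\sigma}$ is bounded by a multiple of $|x|^{2\sigma-2}$. Hence the left-hand side of \eqref{ch1} is
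\[
\les\iint|f(x)||f(x')|\,|x-x'|^{-2+2(\sigma-\alpha)}dx\,dx'\les\|f\|_{L^q}^2,
\]
by Young's inequality and \eqref{exp}. At $t=0$, we also use $\int\dot\chi=0$ and $|\nabla G(x)|\les|x|^{-1}$. They show that \eqref{fac} is $\les\min(1,(N|x|)^{-1})\le(N|x|)^{-(\sigma-\alpha)}$. This gives \eqref{ch2}.
\end{proof}

\begin{lemma}\label{LEM:Gibbs}
Let $g$ be a cutoff. As $N\to\infty$, $g\Ta_\chi$ converges in $L^2(\mu;H^{-\sigma})$, uniformly in $\chi\in\M_N$, to a limit $g\Ta$. The density $d\rho_{g,\chi}/d\mu$ and its inverse are bounded in $L^p(\mu)$ for every finite $p$, and $\rho_{g,\chi}\to\rho_g$ in total variation.
\end{lemma}

\begin{proof}
Integrating \eqref{ch2} in $s$ and summing over dyadic $N$ gives the convergence. By Lemma~\ref{LEM:prod},
\[
|U_g(u+h)|\les\|g\Ta_\chi(u)\|_{H^{-\sigma}}(1+\|h\|_{H^1})^\theta .
\]
Thus \eqref{ch1} with $e=0$ and Lemma~\ref{LEM:Bor} bound $\E_\mu e^{p|U_g|}$ for every $p$. The remaining claims follow.
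\end{proof}

This defines $\Ta(u)\in H^{-\sigma}_\loc$ almost surely for every admissible law. Its restriction to an open ball depends only on $u$ in that ball.

\section{Estimates on null planes}\label{SEC:3}

\subsection{Time reversal}

Let $I=[-T,T]$, and let $\bg$ be a smooth function on $I\times\R^2$ with compact support in $x$. Denote by $P^\bg$ the law on $I$ of the solution of \eqref{SGN} with $g$ replaced by $\bg(t)$ and with law $\vec\mu$ at time $-T$. Write $\check F(t)=F(-t)$ and
\[
W^\bg(u)=\int_IU_{\dt\bg(t)}(u(t))\,dt .
\]
The following is the identity of Jarzynski and Crooks \cite{Jar,Cro} in our setting.

\begin{lemma}\label{LEM:rev}
Let $\nu>0$. For every nonnegative Borel function $X$ of the path,
\[
\int X(u)\,e^{-U_{\bg(-T)}(u(-T))}\,dP^\bg=\int X(\check u)\,e^{-U_{\check\bg(-T)}(u(-T))-W^{\check\bg}(u)}\,dP^{\check\bg}.
\]
\end{lemma}

\begin{proof}
The law $P^0$ is that of $\Psi_*$. Its covariance is even in $t$, so it is invariant under $u\mapsto\check u$. The force $F=\lambda\chi*(\bg\Im\Ta_\chi(u))$ is bounded in $L^2$, and it is a $C^1$ function of $t$ with values in test functions. Girsanov's theorem and an integration by parts in time give
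\[
\log\frac{dP^\bg}{dP^0}=A^\bg(u)-\frac12\int_I\jb{F,\dt u}\,dt,
\]
where
\[
-2\nu A^\bg(u)=\jb{F,\dt u}\Big|_{-T}^T+\int_I\Big(\jb{F,(1-\Delta)u}-\jb{\dt F,\dt u}+\tfrac12\|F\|_{L^2}^2\Big)dt .
\]
By the chain rule,
\[
\int_I\jb{F,\dt u}\,dt=U_{\bg(T)}(u(T))-U_{\bg(-T)}(u(-T))-W^\bg(u).
\]
Hence
\[
e^{-U_{\bg(-T)}(u(-T))-\frac12W^\bg(u)}\frac{dP^\bg}{dP^0}
=\exp\Big(A^\bg(u)-\tfrac12U_{\bg(-T)}(u(-T))-\tfrac12U_{\bg(T)}(u(T))\Big).
\]
The right-hand side is unchanged under $(\bg,u)\mapsto(\check\bg,\check u)$, while $W^{\check\bg}(\check u)=-W^\bg(u)$. The claim follows.
\end{proof}

Taking $\bg=g$, we see that $\vec\rho_{g,\chi}$ is invariant for \eqref{SGN} when $\nu>0$. For fixed $\chi$, the solution converges in probability as $\nu\to0$, by Gronwall's inequality. So invariance holds for $\nu=0$ as well. Now let $u$ solve \eqref{SGN} with a cutoff $g$ and initial law $\vec\mu$. Invariance, Lemma~\ref{LEM:Gibbs}, and H\"older's inequality give
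\begin{equation}\label{fixed}
\|X(\vec u(t))\|_{L^p(\Omega)}\les\|X\|_{L^{p'}(\vec\mu)}\qquad\text{for }1\le p<p'<\infty,
\end{equation}
uniformly in $t$.

\subsection{The nonlinearity on a null plane}

\begin{proposition}\label{PROP:null}
Let $g$ be a cutoff supported in $B_R$, and let $u$ solve \eqref{SGN} with initial law $\vec\mu$. Let $|e|=1$ and $a\in\R$. Let $f$ be bounded and supported in $\{x\in B_R:a+e\cdot x\ge0\}$. Then, for all $m\ge2$,
\[
\Big\|\int f\,\Ta_\chi(u)[a]\,dx\Big\|_{L^m(\Omega)}\les\sqrt m\,\|f\|_{L^q},\qquad
\Big\|\int f\,\dot\Ta_\chi(u)[a]\,dx\Big\|_{L^m(\Omega)}\les m\,\|f\|_{L^q}.
\]
\end{proposition}

\begin{proof}
The constants will not depend on $\nu$, so by Fatou's lemma we may assume $\nu>0$. By Lemma~\ref{LEM:Gibbs} and the Cauchy--Schwarz inequality, we may replace $u$ by the stationary solution with law $\vec\rho_{g,\chi}$. After a time translation, $a=0$. We may assume that $N$ is large, since otherwise the claim follows from $|\Ta_\chi|=\gamma_\chi$ and \eqref{dot}.

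Fix $\eps=\frac{1-\alpha}2$ and an integer $n\ge2+1/\eps$, and assume $N\ge n+1$. Put $T=R+2$ and $I=[-T,T]$, and regard $u$ as started at time $-T$.

\smallskip\noindent
$\bullet$ \textbf{Part 1:} Switching off the interaction.

Let $\eta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
\[
\bg(t,x)=g(x)\,\eta\big(N(t-e\cdot x)-n\big).
\]
Then $\bg(-T)=g$ and $\bg(T)=0$. Let $\tilde u$ solve the equation with $\bg$ in place of $g$, with the same noise and the same data at time $-T$. Put
\[
d(a)=\sup\{|u-\tilde u|(t,x):t\in I,\ t-e\cdot x\le a\}.
\]
This function is bounded. It vanishes for very negative $a$, because $u-\tilde u$ has bounded support in $I\times\R^2$.

Let $a_1=(n-1)/N$. Each of the two convolutions in the nonlinearity shifts $t-e\cdot x$ by at most $1/N$. So Duhamel's formula and \eqref{marg} give
\[
d(a)\les N^\alpha\int_{-\infty}^a\Big(d(a'+2/N)+\ind_{a'\ge a_1}\Big)da' .
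\]
Let $\kappa=\eps N\log N$ and $d_*=\sup_ae^{-\kappa(a-a_1)}d(a)<\infty$. Then
\[
d_*\les N^\alpha\kappa^{-1}(N^{2\eps}d_*+1)\les\frac{d_*+1}{\log N}.
\]
Hence $d_*\le1$ for large $N$, and $d(1/N)\le N^{-\eps(n-2)}\le N^{-1}$. On the plane $t=e\cdot x$ with $|x|\le R$, this gives
\[
|\Ta_\chi(u)-\Ta_\chi(\tilde u)|\les1,\qquad |\dot\Ta_\chi(u)-\dot\Ta_\chi(\tilde u)|\les1+|\dot\chi*u| .
\]
By Lemma~\ref{LEM:Gibbs}, the $L^m(\Omega)$-norm of $\dot\chi*u(t,x)$ is $\les\sqrt m$. So it suffices to prove the proposition for $\tilde u$.

\smallskip\noindent
$\bullet$ \textbf{Part 2:} Reversing time.

Since $\check\bg(-T)=0$, Lemma~\ref{LEM:rev} reads
\begin{equation}\label{rev}
\E[X(\tilde u)]=Z_{g,\chi}^{-1}\int X(\check u)\,e^{-W^{\check\bg}(u)}\,dP^{\check\bg}(u).
\end{equation}
Time reversal maps the plane $t=e\cdot x$ to the plane $t=-e\cdot x$. For the rest of the proof, traces $F[a]$ are taken with respect to the direction $-e$. In this notation,
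\[
\check\bg[a](x)=g(x)\,\eta(-Na-n),
\]
which vanishes for $a\le a_*:=-(n+1)/N$. We use this formula to define $\check\bg$ for all times.

The measure $P^{\check\bg}$ is the law on $I$ of $\mathbf u=\Psi_*+r(\Psi_*)$, where $r=r(\psi)$ is the solution of
\[
r=-\lambda\LL^{-1}\big(\chi*(\check\bg\Im\Ta_\chi(\psi+r))\big)
\]
that vanishes for $t\le-T$. Define
\[
X_1=\int f\,\Ta_\chi(\mathbf u)[0]\,dx,\qquad X_2=\int f\,\dot\Ta_\chi(\mathbf u)[0]\,dx,\qquad W=W^{\check\bg}(\mathbf u).
\]
These are functions of $\Psi_*$, and
\begin{equation}\label{work}
|W|\les N\int_{a_*}^{a_*+1/N}\Big|\int g\,\Ta_\chi(\mathbf u)[a]\,dx\Big|\,da .
\end{equation}
We have $Z_{g,\chi}\sim1$. By \eqref{rev} and the Cauchy--Schwarz inequality, it remains to show that
\begin{equation}\label{goal}
\E e^{2|W|}\les1,\qquad \|X_1\|_{L^m}\les\sqrt m\,\|f\|_{L^q},\qquad\|X_2\|_{L^m}\les m\|f\|_{L^q}.
\end{equation}

\smallskip\noindent
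$\bullet$ \textbf{Part 3:} A deterministic estimate in the layer.

Fix a realization $\psi$ of $\Psi_*$ and an element $h$ of the Cameron--Martin space $\mathcal H$. The solution corresponding to $\psi+h$ is $\psi+y$, where $y=h+r$ and
\[
r=-\lambda\LL^{-1}(\chi*H),\qquad H=\check\bg\Im\big(\Ta_\chi(\psi)e^{i\beta\chi*y}\big).
\]
Put $\mathrm w(a)=1+N|a|$ and $M=2/(1-\theta)$, and define
\[
Y=\sup_a\mathrm w(a)^{-M}\|y[a]\|_{H^1},\qquad
B(\psi)=1+\int_\R N\mathrm w(a)^{-2}\|g\,\Ta_\chi(\psi)[a]\|_{H^{-\sigma}}\,da .
\]
We have $\|H[a]\|_{L^2}\les N^\alpha\le N$. In particular, $Y<\infty$ by Lemma~\ref{LEM:layer}.

By \eqref{trace}, $\|(\chi*y)[a]\|_{H^1}$ and $\|(\dot\chi*y)[a]\|_{H^1}$ are $\les\mathrm w(a)^MY$. So Lemma~\ref{LEM:prod} gives
\[
\|H[a]\|_{H^{-1}}\les\|g\,\Ta_\chi(\psi)[a]\|_{H^{-\sigma}}\,\mathrm w(a)^{M\theta}(1+Y)^\theta .
\]
For $a_*\le a'\le a+1/N$ we have $\mathrm w(a')\les\mathrm w(a)$. Therefore Lemma~\ref{LEM:layer}\,(ii) yields
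\[
\|r[a]\|_{H^1}\les\mathrm w(a)^{M\theta+2}B(\psi)(1+Y)^\theta .
\]
Since $M\theta+2=M$, Lemma~\ref{LEM:layer}\,(i) gives $Y\le\|h\|_{\mathcal H}+CB(\psi)(1+Y)^\theta$. As $\theta<1$, we conclude that
\begin{equation}\label{Y}
1+Y\les B(\psi)^{\frac1{1-\theta}}+\|h\|_{\mathcal H}.
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Part 4:} Conclusion.

By \eqref{ch1} and Chebyshev's inequality, there is a set $A$ of probability at least $\frac12$ on which
\[
B(\psi)\les1,\qquad\|f\,\Ta_\chi(\psi)[0]\|_{H^{-\sigma}}+\|f\,\dot\Ta_\chi(\psi)[0]\|_{H^{-\sigma}}\les\|f\|_{L^q}.
\]
Note that
\[
\dot\Ta_\chi(\psi+y)=\big(\dot\Ta_\chi(\psi)+i\beta(\dot\chi*y)\Ta_\chi(\psi)\big)e^{i\beta\chi*y}.
\]
Hence, for $\psi\in A$ and $h\in\mathcal H$, Lemma~\ref{LEM:prod}, \eqref{work}, and \eqref{Y} give
\begin{align*}
|W(\psi+h)|&\les(1+\|h\|_{\mathcal H})^\theta,\\
|X_1(\psi+h)|&\les\|f\|_{L^q}(1+\|h\|_{\mathcal H})^\theta,\\
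|X_2(\psi+h)|&\les\|f\|_{L^q}(1+\|h\|_{\mathcal H})^{1+\theta}.
\end{align*}
Now \eqref{goal} follows from Lemma~\ref{LEM:Bor}.
\end{proof}

\section{Convergence with a spatial cutoff}

\subsection{Linear waves in a rough potential}

This subsection is deterministic. Let $\zeta=(\omega,k)$ be the variable dual to $(t,x)$, and let $d(\zeta)=\big||\omega|-|k|\big|$. The letters $K,D,M$ denote dyadic integers $1,2,4,\dots$

For $D\le K$, fix a set $\mathcal E_{K,D}$ of $O(\sqrt{K/D})$ unit vectors such that every unit vector is within angle $\sqrt{D/K}$ of one of them. Let $\phi\in C_c^\infty(\R)$ be real, even, and equal to $1$ on $[-4,4]$. For $e\in\mathcal E_{K,D}$, let $\Pi_{e,K,D}$ be the Fourier multiplier with symbol
\[
\phi\Big(\frac\omega K\Big)\,\phi\Big(\frac{\omega+e\cdot k}D\Big)\,\phi\Big(\frac{e^\perp\cdot k}{\sqrt{KD}}\Big).
\]
It averages over a null plate of dimensions $K^{-1}\times D^{-1}\times(KD)^{-1/2}$. For $\delta>0$, define
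\[
\|V\|_\delta=\sup_{D\le K}\ \sup_{e\in\mathcal E_{K,D}}K^{-\frac14+\delta}D^{-\frac34}\|\Pi_{e,K,D}V\|_{L^\infty(\R^3)} .
\]
For $\Lambda\ge2$, define
\[
\|w\|_{X_\Lambda}^2=\int(\Lambda+|\zeta|)(\Lambda+d(\zeta))\,|\widehat w(\zeta)|^2d\zeta .
\]
By the Cauchy--Schwarz inequality in $\omega$, we have $\sup_t\|w(t)\|_{L^2}\les\|w\|_{X_\Lambda}$.

\begin{lemma}\label{LEM:bil}
Let $V$ be bounded with compact support, and let $\delta>0$. Then
\[
\Big|\int_{\R^3}Vww'\Big|\les_\delta\Lambda^{-1}\|V\|_\delta\|w\|_{X_\Lambda}\|w'\|_{X_\Lambda}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma_{K,D}=\{|\zeta|\le K,\ d(\zeta)\le D\}$. We first show that, if $\widehat w$ is supported in $\{|\zeta|\le D\}$, then
\begin{equation}\label{sq}
\|\widehat{Vw}\|_{L^2(\Gamma_{K,D})}\les K^{\frac12-\delta}D^{\frac12}\|V\|_\delta\|w\|_{L^2}.
\end{equation}
For each $\zeta\in\Gamma_{K,D}$ there is $e\in\mathcal E_{K,D}$ with $|\omega+e\cdot k|\le\frac32D$ and $|e^\perp\cdot k|\le\sqrt{KD}$. The symbol of $\Pi_{e,K,D}$ equals $1$ within distance $D$ of $\zeta$. So the Fourier transforms of $Vw$ and $(\Pi_{e,K,D}V)w$ agree at $\zeta$. By Plancherel's identity, the square of the left-hand side of \eqref{sq} is
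\[
\les\sum_{e\in\mathcal E_{K,D}}\|\Pi_{e,K,D}V\|_{L^\infty}^2\|w\|_{L^2}^2
\les(K/D)^{\frac12}K^{\frac12-2\delta}D^{\frac32}\|V\|_\delta^2\|w\|_{L^2}^2 .
\]
This proves \eqref{sq}.

Normalize $\|w\|_{X_\Lambda}=\|w'\|_{X_\Lambda}=1$. Write $w=\sum_Mw_M$, where $\widehat{w_M}$ is the restriction of $\widehat w$ to $M/2<|\zeta|\le M$ (to $|\zeta|\le1$ if $M=1$). Decompose $w'$ in the same way. By symmetry, it suffices to sum $|\int Vw_Mw'_K|$ over $M\le K$.

Split $w_K'=\sum_{M\le D\le K}w'_{K,D}$. The term $D=M$ contains the frequencies with $d(\zeta)\le M$, and a term $D>M$ contains those with $D/2<d(\zeta)\le D$. Then
\[
\|w_M\|_{L^2}\|w'_{K,D}\|_{L^2}\les
\begin{cases}
(\Lambda M)^{-1/2}(\Lambda K)^{-1/2},&D=M,\\
\Lambda^{-1}(KD)^{-1/2},&D>M .
\end{cases}
\]
In both cases the bound equals $\Lambda^{-1}(KD)^{-1/2}$. By \eqref{sq},
\[
\Big|\int Vw_Mw'_{K,D}\Big|\les\Lambda^{-1}K^{-\delta}\|V\|_\delta .
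\]
For each $K$ there are $O(\log^2(2K))$ pairs $(M,D)$, so the sum converges.
\end{proof}

\begin{proposition}\label{PROP:lin}
Let $V$ and $S$ be bounded and supported in $[0,T]\times B_R$, and let $\chi\in\M_N$. The solution of
\[
\LL w+\chi*(V\,\chi*w)=S,\qquad\vec w(0)=0,
\]
satisfies
\[
\|w\|_{C([0,T];L^2)}\le\exp\big(C(1+\|V\|_\delta)\big)\,\|S\|_\delta,
\]
where $C$ depends only on $\delta$, $R$, and $T$.
\end{proposition}

\begin{proof}
Solve the equation for all $t\ge0$, and set $w=0$ for $t<0$. After time $T$ the energy does not increase. Hence $w_\Lambda=e^{-\Lambda t}w\in H^1(\R^3)\subset X_\Lambda$.

The symbol of $e^{-\Lambda t}\LL e^{\Lambda t}$ is
\[
\big(\Lambda+\tfrac\nu2+i(\omega-\omega_k)\big)\big(\Lambda+\tfrac\nu2+i(\omega+\omega_k)\big),\qquad\omega_k=\sqrt{|k|^2+1-\nu^2/4}.
\]
Its modulus is comparable to $(\Lambda+|\zeta|)(\Lambda+d(\zeta))$. Therefore
\[
\|w_\Lambda\|_{X_\Lambda}\les\|\chi*(V\,\chi*w_\Lambda)\|_{X_\Lambda^*}+\|Se^{-\Lambda t}\|_{X_\Lambda^*}.
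\]
Convolution with $\chi$ is a contraction on $X_\Lambda$ and on its dual. Write $Se^{-\Lambda t}=Sw^0$, where $w^0$ is $e^{-\Lambda t}$ times a fixed test function equal to $1$ on $[0,T]\times B_R$. Then $\|w^0\|_{X_\Lambda}\le e^{C\Lambda}$, and Lemma~\ref{LEM:bil} gives
\[
\|w_\Lambda\|_{X_\Lambda}\les\Lambda^{-1}\|V\|_\delta\|w_\Lambda\|_{X_\Lambda}+e^{C\Lambda}\|S\|_\delta .
\]
Take $\Lambda$ to be a large multiple of $1+\|V\|_\delta$ and absorb the first term.
\end{proof}

\subsection{Estimates on the potential and the source}

From now on, $\delta>0$ is defined by $1-\frac1q=\frac12-6\delta$. In the rest of this section, $g$ is a cutoff supported in $B_R$, and $u_\chi$ solves \eqref{SGN} with initial law $\vec\mu$. The data and the noise are the same for all $\chi$.

\begin{lemma}\label{LEM:plate}
For $m\ge2$,
\[
\big\|\,\|\ind_{[0,T]}\,g\,\Ta_\chi(u_\chi)\|_{2\delta}\big\|_{L^m(\Omega)}\les\sqrt m,\qquad
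\big\|\,\|\ind_{[0,T]}\,g\,\dot\Ta_\chi(u_\chi)\|_{2\delta}\big\|_{L^m(\Omega)}\les m .
\]
\end{lemma}

\begin{proof}
Let $V=\ind_{[0,T]}g\Ta_\chi(u_\chi)$ and $\Pi=\Pi_{e,K,D}$. Let $\Phi$ be the inverse Fourier transform of $\phi$. We have
\[
\omega(a+e\cdot x)+k\cdot x=\omega a+(\omega+e\cdot k)(e\cdot x)+(e^\perp\cdot k)(e^\perp\cdot x).
\]
So, with traces taken in the direction $e$,
\[
(\Pi V)[a_0](x_0)=\int K\Phi(K(a_0-a))\int\varphi(x_0-x)\,V[a](x)\,dx\,da,
\]
where $\varphi(x)=D\sqrt{KD}\,\Phi(De\cdot x)\,\Phi(\sqrt{KD}\,e^\perp\cdot x)$. Only a bounded set of $a$ contributes. Since $\Phi$ decays rapidly,
\[
\|\varphi(x_0-\cdot)\|_{L^q(B_R)}\les\jb{x_0}^{-4}(K^{\frac12}D^{\frac32})^{1-\frac1q}\le\jb{x_0}^{-4}K^{\frac14-3\delta}D^{\frac34}.
\]
Apply Proposition~\ref{PROP:null} for each $a$, with $f(x)=\varphi(x_0-x)g(x)\ind_{[0,T]}(a+e\cdot x)$. By Minkowski's inequality,
\[
\|\Pi V(z)\|_{L^m(\Omega)}\les\sqrt m\,\jb z^{-4}K^{\frac14-3\delta}D^{\frac34},\qquad z\in\R^3 .
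\]

Let $p=4/\delta$. We may assume $m\ge p$. Bernstein's inequality gives $\|\Pi V\|_{L^\infty}\les K^{3/p}\|\Pi V\|_{L^p}$. For each $K$ there are $O(K^{1/2})$ pairs $(D,e)$. Bounding the supremum in $\|V\|_{2\delta}$ by an $\ell^p$-sum and using Minkowski's inequality again, we obtain
\[
\big\|\,\|V\|_{2\delta}\big\|_{L^m(\Omega)}^p\les m^{p/2}\sum_KK^{\frac12+3-\delta p}\les m^{p/2}.
\]
The proof for $\dot\Ta_\chi$ is the same.
\end{proof}

\subsection{Convergence of the regularized dynamics}

\begin{proposition}\label{PROP:cauchy}
There is $\kappa>0$ such that, for all $\chi^0,\chi^1\in\M_N$,
\[
\E\|u_{\chi^0}-u_{\chi^1}\|_{C([0,T];L^2)}\les N^{-\kappa}.
\]
\end{proposition}

\begin{proof}
Let $\chi=(1-s)\chi^0+s\chi^1$. The remainder $u_\chi-\Psi$ solves an integral equation in $C([0,T];H^1)$ whose nonlinearity is $C^1$ in $s$ and in the unknown. So it is $C^1$ in $s$. On $[0,T]$, the derivative $w=\partial_su_\chi$ solves
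\[
\LL w+\chi*(V\,\chi*w)=S,\qquad\vec w(0)=0,
\]
where
\begin{align*}
V&=\lambda\beta\,\ind_{[0,T]}\,g\Re\Ta_\chi(u_\chi),\\
S&=-\lambda\ind_{[0,T]}\Big(\dot\chi*\big(g\Im\Ta_\chi(u_\chi)\big)+\chi*\big(g\Im\dot\Ta_\chi(u_\chi)\big)\Big).
\end{align*}
By Lemma~\ref{LEM:plate}, $\exp(C\|V\|_\delta)$ has bounded moments for every $C$. The same lemma bounds the moments of $\|S\|_{2\delta}$, because convolution with $\chi$ or $\dot\chi$ commutes with $\Pi_{e,K,D}$ and is bounded on $L^\infty$.

At a fixed time the source is small. Indeed, $\|\dot\chi*F\|_{H^{-2}}\les N^{-1}\|F\|_{H^{-1}}$ by \eqref{moll}. Together with Lemma~\ref{LEM:chaos} and \eqref{fixed}, this gives
\[
\big\|\,\|S\|_{L^1_tH^{-2}_x}\big\|_{L^{3/2}(\Omega)}\les N^{-(\sigma-\alpha)/2}.
\]
The kernel of $\Pi_{e,K,D}$ has norm $\les K^4$ in $L^\infty_tH^2_x$. Separating $K\le K_0$ from $K>K_0$, we get
\[
\|S\|_\delta\les K_0^4\|S\|_{L^1_tH^{-2}_x}+K_0^{-\delta}\|S\|_{2\delta}.
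\]
Choose $K_0=N^{(\sigma-\alpha)/10}$. Then the $L^{3/2}(\Omega)$-norm of $\|S\|_\delta$ is $\les N^{-\kappa}$ for some $\kappa>0$. Proposition~\ref{PROP:lin} and H\"older's inequality give $\E\|w\|_{C([0,T];L^2)}\les N^{-\kappa}$, uniformly in $s$. It remains to integrate in $s$.
\end{proof}

\begin{proposition}\label{PROP:cut}
There is a process $u^g$, independent of the choice of $\chi_1$, such that
\[
\vec u_{\chi_N}-\vec u^{\,g}\longrightarrow0\quad\text{in }L^1\big(\Omega;C([0,T];\vec H^{1-\sigma})\big)
\]
for every $T$. The law of $\vec u^{\,g}(t)$ has a density with respect to $\vec\mu$ that is bounded in $L^2(\vec\mu)$, uniformly in $t$. Moreover,
\[
\LL u^g+\lambda g\Im\Ta(u^g)=\sqrt{2\nu}\,\xi .
\]
The measure $\vec\rho_g=\rho_g\otimes\mu_0$ is invariant. For each $t_0>0$, $\vec u^{\,g}(t_0+\cdot)$ is almost surely the solution with data $\vec u^{\,g}(t_0)$ and the shifted noise.
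\end{proposition}

\begin{proof}
Write $u_N=u_{\chi_N}$ and $\Ta_N=\Ta_{\chi_N}$. Summing Proposition~\ref{PROP:cauchy} over dyadic scales, we see that $u_N-\Psi$ converges in $L^1(\Omega;C([0,T];L^2))$, and that the limit does not depend on $\chi_1$. This defines $u^g$. By \eqref{fixed} and duality, the densities of $\vec u_N(t)$ are bounded in $L^2(\vec\mu)$. The bound passes to the law of $u^g(t)$.

For $N\ge N'$, split $g\Ta_N(u_N)-g\Ta(u^g)$ into
\[
g(\Ta_N-\Ta_{N'})(u_N)+g\big(\Ta_{N'}(u_N)-\Ta_{N'}(u^g)\big)+g(\Ta_{N'}-\Ta)(u^g).
\]
By Lemma~\ref{LEM:Gibbs} and the density bounds, the first and third terms tend to zero in $L^1(\Omega\times[0,T];H^{-\sigma})$ as $N'\to\infty$, uniformly in $N$. For fixed $N'$, the second tends to zero as $N\to\infty$. Hence the nonlinear term in \eqref{SGN} converges to $\lambda g\Im\Ta(u^g)$ in this space.

The linear energy estimate now gives convergence in $\vec H^{1-\sigma}$, and with it the equation and the density bound for the pair $\vec u^{\,g}(t)$. Invariance passes to the limit because $\vec\rho_{g,\chi_N}\to\vec\rho_g$ in total variation. The last claim follows from the same property of \eqref{SGN} and Lemma~\ref{LEM:Lus}.
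\end{proof}

\section{Global well-posedness and invariance of the Gibbs measure}

\subsection{Construction of the Gibbs measure on the plane}

\begin{proposition}\label{PROP:ac}
For each $R\ge1$, the following hold uniformly in the cutoff $g$ and in $\chi\in\M_N$.

\noindent\textup{(i)} The expectation of $\|u\|_{H^{-2}(B_R)}^2$ under $\rho_{g,\chi}$ is bounded.

\noindent\textup{(ii)} The restrictions of $\rho_{g,\chi}$ to $B_R$ are uniformly absolutely continuous with respect to that of $\mu$.
\end{proposition}

\begin{proof}
Let $\mathbb D=B_{R+2}$. Under $\mu$, write $u=h+\varphi$. Here $\varphi$ is the Dirichlet free field on $\mathbb D$, extended by zero, and $h$ is independent of $\varphi$ and solves $(1-\Delta)h=0$ in $\mathbb D$. Let $G_{\mathbb D}$ be the covariance of $\varphi$, and let $d,d'$ be the distances from $x,x'\in\mathbb D$ to $\partial\mathbb D$. Comparison with the Green function of $-\Delta$ on the disc, and the maximum principle, give
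\[
G_{\mathbb D}(x,x')\le\frac1{4\pi}\log\Big(1+\frac{Cdd'}{|x-x'|^2}\Big),\qquad
G(x-x')-G_{\mathbb D}(x,x')\le\frac1{2\pi}\log\frac1d+C .
\]

Let $\mathbb D_N$ be the set of points of $\mathbb D$ with $d\ge2/N$, and let $\Xi=\gamma_\chi e^{i\beta\chi*\varphi}$. Averaging these bounds against $\chi$, we find that on $\mathbb D_N$
\[
\E\big[\Xi(x)\overline{\Xi(x')}\big]\les(dd')^{-\alpha}\Big(1+\frac{dd'}{|x-x'|^2}\Big)^\alpha\les(dd')^{-\alpha}+|x-x'|^{-2\alpha}.
\]
The right-hand side is integrable against $|x-x'|^{2\sigma-2}$. For the first term, this is because $\alpha<1$ and the integrals of $|x-x'|^{2\sigma-2}$ over circles in $\mathbb D$ are bounded, as $\sigma>\frac12$. Hence $\E\|f\Xi\|_{H^{-\sigma}}^2\les1$ whenever $|f|\le\ind_{\mathbb D_N}$. By Lemmas~\ref{LEM:prod} and~\ref{LEM:Bor},
\begin{equation}\label{dir}
\E\exp\Big(p\Big|\int f\,\Xi\,dx\Big|\Big)\le C_p\qquad\text{whenever }|f|\le\ind_{\mathbb D_N}.
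\end{equation}

Now $\Ta_\chi(u)=e^{i\beta\chi*h}\Xi$, and the first factor has modulus one. The points within distance $2/N$ of $\partial\mathbb D$ contribute $O(N^{\alpha-1})$ to $U_g$. The remaining points outside $\mathbb D$ contribute a function of $h$ alone. So \eqref{dir} has two consequences, both uniform in $g$, $\chi$, and $h$.

\begin{itemize}
\item[(a)] Under $\rho_{g,\chi}$, the conditional law of $\varphi$ given $h$ has a density with respect to its Gaussian law that is bounded in $L^2$.
\item[(b)] If $f$ is supported in a ball of radius one, then $\|\int f\Ta_\chi\,dx\|_{L^2(\rho_{g,\chi})}\les\|f\|_{L^\infty}$. Here we take $\mathbb D$ concentric with that ball, so the constant does not depend on its position.
\end{itemize}

Let $f\in L^2$ be supported in $\mathbb D$, and put $\tilde f=\chi*G*f$. Then $|\tilde f(x)|\les e^{-|x|/2}\|f\|_{L^2}$. Two Gaussian integrations by parts give
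\[
\E_{\rho_{g,\chi}}\jb{u,f}^2=\jb{f,G*f}+\E_{\rho_{g,\chi}}\Big[\Big(\lambda\int g\tilde f\Im\Ta_\chi\Big)^2-\lambda\beta\int g\tilde f^2\Re\Ta_\chi\Big].
\]
Decomposing the plane into unit squares and using (b), we bound this by $C\|f\|_{L^2}^2$. The embedding $H_0^2(\mathbb D)\subset L^2(\mathbb D)$ is Hilbert--Schmidt, so the second moment of $\|u\|_{H^{-2}(\mathbb D)}$ is bounded. This proves (i).

By (a), the same bound holds for $\varphi$, and hence for $h$. By interior elliptic regularity, $\|h\|_{H^1(B_{R+1})}$ has a bounded second moment under $\rho_{g,\chi}$, and also under $\mu$.

Let $A$ be an event depending on $u|_{B_R}$. Put $\pi(h)=\PP(h+\varphi\in A)$, with $\varphi$ Gaussian. Suppose that $h$ and $h'$ have norm at most $M$ in $H^1(B_{R+1})$. On $B_R$, the difference $h-h'$ agrees with an element of $H_0^1(\mathbb D)$ of norm $\les M$. The Cameron--Martin theorem gives $\pi(h)\le e^{CM^2}\pi(h')^{1/2}$. Averaging over $h'$ under $\mu$, we get $\pi(h)\les e^{CM^2}\mu(A)^{1/2}$ for large $M$. With (a), this yields
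\[
\rho_{g,\chi}(A)\les M^{-2}+e^{CM^2}\mu(A)^{1/4},
\]
which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:1}\,\textup{(i)}]
Both bounds in Proposition~\ref{PROP:ac} pass to $\rho_g$. The first gives tightness. Suppose that $\rho_{g_n}\to\rho_\infty$ weakly, after passing to a subsequence. On each ball, the densities with respect to $\mu$ are uniformly integrable. By the Dunford--Pettis theorem they converge weakly in $L^1(\mu)$. Hence $\vec\rho_\infty$ is admissible, and
\begin{equation}\label{setwise}
\int F\,d\vec\rho_{g_n}\longrightarrow\int F\,d\vec\rho_\infty
\end{equation}
for every bounded measurable $F$ that depends only on the data in some ball.
\end{proof}

\subsection{Global well-posedness on the plane}\label{SUBSEC:plane}

The regularized equation has finite speed of propagation up to a negligible error.

\begin{lemma}\label{LEM:speed}
Let $r+T\le R<R'$. Let $u$ and $u'$ solve \eqref{SGN} with the same $\chi\in\M_N$ and with coefficients $g$ and $g'$, each of which is a cutoff or identically one. Suppose that the coefficients, the data, and the noises agree on $B_{R'}$. Then
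\[
\|\vec u-\vec u\,'\|_{C([0,T];\vec H^1(B_r))}\longrightarrow0\qquad\text{as }N\to\infty,
\]
uniformly in the data and the noise.
\end{lemma}

\begin{proof}
The two linear solutions agree in the interior of $\bC_{R'}$. Let $F$ and $F'$ be the two nonlinear terms, and put
\[
d_j(t)=\sup\{|F-F'|(t,x):|x|\le R+2j/N-t\},\qquad0\le t\le R .
\]
If $R+2(j+1)/N<R'$, then \eqref{kernel} gives
\[
d_j(t)\les N^\alpha\int_0^t(t-t')\,d_{j+1}(t')\,dt' .
\]
We iterate this $J\sim(R'-R)N$ times and use the trivial bound $d_J\les N^\alpha$. This gives
\[
d_0\les N^\alpha\,\frac{(CN^\alpha R^2)^J}{(2J)!}\longrightarrow0 .
\]
The energy estimate in the cone $\bC_R$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:1}\,\textup{(ii)}]
Fix $r+T<R<R'<R''$. Let $g$ be a cutoff that equals $1$ on $B_{R'}$ and is supported in $B_{R''}$. We compare three solutions of \eqref{SGN}:
\begin{itemize}
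\item $u_N$, with coefficient $1$;
\item $u_N^g$, with coefficient $g$;
\item $u_N^\loc$, with coefficient $1$ and with the data and the noise multiplied by $g$.
\end{itemize}
By Lemma~\ref{LEM:speed}, their differences tend to zero in $C([0,T];\vec H^1(B_r))$.

Suppose first that the data have law $\vec\mu$. By Proposition~\ref{PROP:cut}, $\vec u_N^{\,\loc}$ converges in probability to $\vec u^{\,g}$ in $C([0,T];\vec H^{-\eps}(B_r))$. On $[0,T]\times B_r$, the limit solves \eqref{SGR} and does not depend on $\chi_1$. At each time, its law on $B_r$ is absolutely continuous with respect to that of $\vec\mu$.

Now $u_N^\loc$ is a function of the data and the noise in $B_{R''}$. Convergence in probability and almost sure statements are preserved under an absolutely continuous change of measure. So all these conclusions hold whenever the joint law of the data and the noise in $B_{R''}$ is absolutely continuous with respect to the Gaussian one. They then hold for $u_N$ as well.

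For an admissible law we may take $r$ and $T$ arbitrarily large, which gives the global solution. The limit is a function of the data and the noise in $B_{R''}$, where $R''$ can be any number larger than $r+T$. Applying this to a countable family of cylinders, with arbitrary centers, that cover the interior of a cone gives the statement on the domain of dependence.

Finally, on any bounded region, the solution and the solution restarted at time $t_0$ agree with those of Proposition~\ref{PROP:cut} for a large enough cutoff. So the last claim follows from that proposition and local absolute continuity.
\end{proof}

\subsection{Invariance of the Gibbs measure $\vec\rho_\infty$}

\begin{proof}[Proof of Theorem~\ref{THM:1}\,\textup{(iii)}]
Let $\varphi$ be a bounded continuous function of the data in a ball, and fix $t$. Let $F$ be the conditional expectation of $\varphi(\vec u(t))$ given $\vec u(0)$. By Subsection~\ref{SUBSEC:plane}, $F$ is a bounded measurable function of the data in a larger ball, defined $\vec\mu$-almost everywhere. For large $n$, it agrees almost everywhere with the same expectation for $u^{g_n}$. Proposition~\ref{PROP:cut} therefore gives
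\[
\int F\,d\vec\rho_{g_n}=\int\varphi\,d\vec\rho_{g_n}.
\]
By \eqref{setwise}, we can pass to the limit on both sides. Hence $\vec u(t)$ has law $\vec\rho_\infty$.
\end{proof}

\subsection{The periodic problem}

\begin{proof}[Proof of Theorem~\ref{THM:2}]
Let $\vec\mu^{\,\ell}$ be the periodic Gaussian measure. The periodic Green function differs from $G$ by a smooth function near the origin. So Lemmas~\ref{LEM:Gibbs} and~\ref{LEM:rev} hold on $\T^2_\ell$ with $g\equiv1$, with the same proofs. In particular, the regularized Gibbs measures are invariant and converge to $\vec\rho^{\,\ell}$ in total variation, and $\vec\rho^{\,\ell}$ is equivalent to $\vec\mu^{\,\ell}$. As in \eqref{fixed}, the laws of $\vec u_N(t)$ are uniformly absolutely continuous with respect to $\vec\mu^{\,\ell}$.

View the data and the noise as periodic distributions on the plane. On a ball of radius $R''<\ell/2$, the periodic white noises have the same laws as those on the plane. On a slightly larger disc, both the periodic and the planar free field are a Dirichlet field plus an independent solution of $(1-\Delta)h=0$. By the Cameron--Martin theorem, their laws on the ball are equivalent.

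Thus the argument of Subsection~\ref{SUBSEC:plane} applies with $T=\ell/4$ and $r=\ell/8$, around any point. Finitely many such balls cover the torus. So the solution maps on $[0,\ell/4]$ converge in measure, with values in $C([0,\ell/4];\vec H^{-\eps}(\T^2_\ell))$. The limit solves \eqref{SGR} and does not depend on $\chi_1$.

The solution on $[\ell/4,\ell/2]$ is obtained by applying the same map to $\vec u_N(\ell/4)$ and the shifted noise. By Lemma~\ref{LEM:Lus}, it also converges in probability, and by absolute continuity the limit again solves \eqref{SGR}. Induction gives convergence on $\R_+$. Invariance of $\vec\rho^{\,\ell}$ follows from the convergence in total variation of the regularized Gibbs measures.
\end{proof}

\end{document}
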